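\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.85in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\uwt}{u_{\mathrm{wt}}}
\newcommand{\Lwt}{\mathcal{L}_{\mathrm{wt}}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{hyp}{Hypothesis}
\newtheorem*{thminf}{Main result (informal summary)}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Selection of pattern-forming fronts with unstable wakes}
\end{center}
\begin{center}
Claude\\
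Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the marginal stability conjecture for pattern-forming invasion fronts whose wake may be unstable. We treat pulled and pushed fronts in parabolic systems. Instead of stability of the wave train behind the front, we assume that its disturbances, small or large, cannot keep up with the front. The front then attracts an open set of initial data that contains compactly supported functions. A pulled front relaxes only algebraically, while an unstable wave train amplifies disturbances exponentially with distance, which suggests that the pattern survives only over a length $O(\log t)$. Our main theorem shows that the selected wave number is in fact attained, with error $O(1/t)$, on a zone whose length grows linearly in time. The reason is that the front emits a signal which is analytic in time up to an exponentially small error. We verify all assumptions for the complex Ginzburg--Landau equation with arbitrary linear dispersion and nonlinear dispersion $|\beta|<\sqrt3$, including Benjamin--Feir unstable parameters. This proves the existence of the expanding band of unstable plane waves observed by Nozaki and Bekki in 1983.
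\end{abstract}

\section{Introduction}

A localized disturbance of an unstable state usually spreads as a front. In pattern-forming systems the front leaves behind a periodic pattern with a reproducible wave number. The \emph{marginal stability conjecture} \cite{DL,vS,AHS} predicts the speed and the wave number from the leading edge (pulled fronts) or from a neutral mode at the interface (pushed fronts).

For pulled fronts with a stable constant wake, the conjecture was proved in \cite{AS,Av}. Avery, Carter and de Rijk \cite{ACR} gave the first proof for a pattern-forming front, the pushed front of the FitzHugh--Nagumo system, using the spectral analysis in \cite{ACRS2}. Pulled pattern-forming fronts are known to be stable under localized perturbations \cite{ACRS1}, and their selection is left open in \cite{ACR}.

All of these theorems assume that the wake is stable. The prediction itself makes no such assumption, and it often points to an unstable pattern. One then observes invasion in stages: the predicted pattern appears behind the front and is later destroyed by a slower, secondary front. This occurs in spinodal decomposition \cite{vS} and in predator--prey invasions \cite{SLF}. It is among the open problems discussed in \cite[Section~7.1]{AHS}.

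\medskip\noindent\textbf{The Nozaki--Bekki scenario.} The standard example is the complex Ginzburg--Landau equation
\begin{equation}\label{cgl}
A_t=(1+\ri\alpha)A_{xx}+A-(1+\ri\beta)|A|^2A .
\end{equation}
Marginal stability predicts the speed and wave number
\begin{equation}\label{ck}
c_*=2\sqrt{1+\alpha^2},\qquad k_*=\frac{\alpha+\beta}{\sqrt{1+\alpha^2}+\sqrt{1+\beta^2}} .
\end{equation}
The plane wave with wave number $k$ is unstable if $1+\alpha\beta<2(1+\beta^2)k^2/(1-k^2)$; see \cite{AK}. Thus the predicted wave is unstable for $(\alpha,\beta)=(0,3/2)$, and throughout the Benjamin--Feir regime $1+\alpha\beta<0$. Nozaki and Bekki \cite{NB} found that it is nevertheless selected, and that it fills a band between the front and a chaotic region; see also \cite{SS}.

\medskip\noindent\textbf{Selection with an unstable wake.} We prove that this is a general phenomenon.

\begin{thminf}
Consider a pulled or pushed front that creates a wave train and is marginally spectrally stable in a norm that discounts the far wake. Suppose that solutions stay bounded and that no secondary front invades the wave train as fast as the primary front moves. Then the front attracts an open set of data containing compactly supported functions. Moreover, the solution has the selected wave number on an interval of length proportional to $t$ behind the interface.
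\end{thminf}

We know of no published general selection theorem that allows an unstable wake, and of no earlier proof that an unstable pattern behind a pulled front occupies a linearly growing region.

\subsection{Overview, challenges, and related work}

\noindent\textbf{Large disturbances in the wake.} If the wave train is unstable, the solution need not stay close to it, even up to a phase modulation. The diffusive estimates of \cite{ACR,ACRS1} are then unavailable. A weight $\re^{\kappa\xi}$ restores linear decay, but in this norm the nonlinear terms are as large as the linear ones. Pairing a weighted with an unweighted norm goes back to \cite{PW}. It was used for fronts with a weakly unstable wake in \cite{BGS,Ga}, where the unweighted norm stays small. Here it is only bounded, and we obtain the missing smallness from the absence of secondary fronts.

\medskip\noindent\textbf{Algebraic relaxation against exponential growth.} The position of a pulled front contains a term $\log t$, so the front changes at rate $1/t$ and keeps perturbing its wake. This relaxation was derived formally for pattern-forming fronts in \cite{ESvS}. A weighted bound $\re^{\kappa\xi}|u-q|\lesssim t^{-p}$ controls the solution only for $\xi\gtrsim-\log t$, whatever the value of $p$. To reach $\xi\sim-t$ we must describe the solution with \emph{exponential} accuracy, although it converges algebraically.

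We do so by constructing approximate solutions that are holomorphic in time. Analyticity has been used to justify modulation equations near unstable wave trains \cite{DS}, and trading analyticity for exponential accuracy is familiar from averaging theory \cite{Ne}. The new difficulty is that the analytic signal is not given: the front generates it while coupled to a disordered wake.

\subsection{Notation}

We write $\xi_+=\max(\xi,0)$, and $f\lesssim g$ if $f\le Cg$. The letter $\sigma$ denotes a small positive rate, which may be decreased finitely many times. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Given $\eta,\kappa>0$, put $\omega_\kappa(\xi)=\re^{\kappa\xi}$ for $\xi\le0$ and $\omega_\kappa(\xi)=\re^{\eta\xi}$ for $\xi\ge0$, and
\begin{gather*}
\|v\|_{\kappa,r}=\sup_\xi\frac{\omega_\kappa(\xi)|v(\xi)|}{(1+\xi_+)^r},\qquad \|v\|'_{\kappa,r}=\|v\|_{\kappa,r}+\|v_\xi\|_{\kappa,r},\\
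\|v\|_*=\sup_{\xi\le0}\big(|v|+|v_\xi|\big)+\|v\|_{\kappa,3}.
\end{gather*}
We use standard facts on analytic semigroups in spaces of bounded functions \cite{Lu}.

\subsection{Outline of paper}

Section~\ref{s:main} states the results and Section~\ref{s:over} describes the method. Sections~\ref{s:lin} and~\ref{s:wake} contain the linear and nonlinear estimates. Section~\ref{s:sel} proves selection and Section~\ref{s:zone} constructs the coherent zone. Section~\ref{s:cgl} treats \eqref{cgl}, and Section~\ref{s:disc} discusses what remains open.

\section{Main results}\label{s:main}

In the frame $\xi=x-ct$ we consider
\begin{equation}\label{pde}
u_t=\cA u+F(u),\qquad \cA=D\partial_\xi^2+c\,\partial_\xi,\qquad u(\xi,t)\in\K^n .
\end{equation}
The eigenvalues of $D$ have positive real part, and $F$ is real analytic with $F(0)=0$. Either $\K=\R$, or $\K=\C$ and $F(\re^{\ri\varphi}u)=\re^{\ri\varphi}F(u)$. In the second case $F'(0)$ is complex linear, and a uniform rotation can be absorbed into $F$. Stationary solutions then also represent fronts that are periodic in time. Whenever spectra or complex times appear, we regard \eqref{pde} as a real system and complexify it.

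\subsection{Assumptions}

The first two hypotheses describe a pulled front, as in \cite{Av}.

\begin{hyp}[Marginal stability of the leading edge]\label{h1}
There is $\nu_*\in\K$ with $\eta:=-\Re\nu_*>0$ such that $S(\nu)=D(\nu_*+\nu)^2+c(\nu_*+\nu)+F'(0)$ has the following properties. Zero is an algebraically simple eigenvalue of $S(0)$, with eigenvector $p_0$, and it continues as $\lambda_+(\nu)=a\nu^2+O(\nu^3)$ with $\Re a>0$. Apart from this zero, all eigenvalues of $S(\ri k)$, $k\in\R$, have negative real part.
\end{hyp}

\begin{hyp}[Existence of the front]\label{h2}
There are stationary solutions $q$ and $\uwt$, the latter periodic and nonconstant, with $q-\uwt=O(\re^{\sigma\xi})$ as $\xi\to-\infty$ and $\re^{-\nu_*\xi}q=\xi p_0+O(1)$ as $\xi\to\infty$.
\end{hyp}

By the stationary equation, derivatives of $q-\uwt$ are $O(\re^{\sigma\xi})$ on the left, and derivatives of $q$ are $O((1+\xi)\re^{-\eta\xi})$ on the right. Put $\cL=\cA+F'(q)$ and $\Lwt=\cA+F'(\uwt)$.

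\begin{hyp}[Convective spectral stability]\label{h3}
There are $0<\kappa_-<\kappa<\kappa_+$ such that:
\begin{enumerate}
\item[(i)] For $\kappa'\in\{\kappa_-,\kappa,\kappa_+\}$, the spectrum of $\Lwt$ in the norm $\sup\re^{\kappa'\xi}|v|$ lies in $\{\Re\lambda<0\}$.
\item[(ii)] The only Floquet exponent of $\Lwt v=0$ with real part in $[-\kappa_+,0]$ is the exponent $0$ generated by $\uwt'$, and it is algebraically simple.
\item[(iii)] If $\Re\lambda\ge0$, $\cL v=\lambda v$ and $\|v\|_{\kappa_+,0}<\infty$, then $v=0$.
\end{enumerate}
\end{hyp}

Condition (i) allows $\Lwt$ to have unstable spectrum on $L^\infty$. If $\K=\C$, then $\ri\uwt$ also solves $\Lwt v=0$, so (ii) forces $\uwt$ to be a plane wave.

Spectral information cannot exclude that a disturbance of finite size travels faster than small ones and overtakes the front. The last hypothesis excludes this.

\begin{hyp}[No secondary front keeps up]\label{h4}
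There are $M\ge M_0>\|q\|_\infty$ such that solutions with $\|u(0)\|_\infty\le M_0$ are global and satisfy $|u|\le M$. Moreover, $\uwt$ is the only solution on $\R\times(-\infty,0]$ with $|u|\le M$ and $\sup_{t\le0}\sup_\xi\re^{\kappa\xi}|u-\uwt|<\infty$.
\end{hyp}

\subsection{Statement of main results}

For $\gamma>0$ if $\K=\R$, and for $\gamma\in\C\setminus\{0\}$ if $\K=\C$, define
\[
(\cT_\gamma u)(\xi)=\gamma\,\re^{\nu_*X}u(\xi-X),\qquad X=\eta^{-1}\log|\gamma| .
\]
The prefactor has modulus one, so $\cT_\gamma$ is a group of symmetries of \eqref{pde}. On $z=\re^{-\nu_*\xi}u$ it acts by $z\mapsto\gamma z(\cdot-X)$.

\begin{thm}[Pulled fronts]\label{t:pulled}
Assume Hypotheses~\ref{h1}--\ref{h4}. There are $\delta_c,\sigma>0$ and a set $\mathcal U$, open in the norm $\|\cdot\|_\infty+\|\cdot\|_{\kappa,-4}$ and containing smooth compactly supported functions, such that every solution with $u(0)\in\mathcal U$ has the following properties for large $t$.
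\begin{enumerate}
\item[(i)] \emph{(Selection of the front.)} There is $\gamma_\infty\ne0$ such that
\[
\big\|\cT_{\gamma_\infty t^{-3/2}}^{-1}u(t)-q\big\|_{\kappa,3}\lesssim t^{-1/4}.
\]
In particular, the interface is at $X(t)=-\frac{3}{2\eta}\log t+\eta^{-1}\log|\gamma_\infty|$.
\item[(ii)] \emph{(Coherent zone of linear length.)} There is a phase function $\phi(\xi,t)$ such that
\begin{equation}\label{zone}
\big|u(X(t)+\xi,t)-\uwt(\xi+\phi(\xi,t))\big|+|\phi_\xi(\xi,t)|\lesssim t^{-1}+\re^{\sigma\xi}\qquad\text{for }-\delta_ct\le\xi\le0 .
\end{equation}
\end{enumerate}
\end{thm}

The local wave number in \eqref{zone} is $1+\phi_\xi$ times that of $\uwt$. The term $\re^{\sigma\xi}$ accounts for the interface. Data in $\mathcal U$ need not be close to the wave train far behind the front.

\begin{thm}[Pushed fronts]\label{t:pushed}
Let $q$ be a stationary solution with $q-\uwt=O(\re^{\sigma\xi})$ as $\xi\to-\infty$ and $q=O(\re^{-\eta'\xi})$ as $\xi\to\infty$. Let $0<\eta<\eta'$, $\nu_*=-\eta$ and $0<\kappa<\kappa_+$. Assume Hypothesis~\ref{h3}(i) for $\kappa'=\kappa$, and Hypothesis~\ref{h4}. Assume that the spectrum of $\cL$ in the norm $\|\cdot\|_{\kappa_+,0}$ lies in $\{\Re\lambda\le-\sigma\}$, except for a semisimple eigenvalue $0$ with eigenspace spanned by $q'$ (and $\ri q$ if $\K=\C$).

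Then there are $\eps,\mu,\delta_c>0$ such that, if $\|u(0)\|_\infty\le M_0$ and $\|u(0)-q\|_{\kappa,0}\le\eps$, then
\[
\sup_{\xi\ge-\delta_ct}|u(\xi,t)-\cT_{\gamma_\infty}q(\xi)|\lesssim\re^{-\mu t}
\]
for some $\gamma_\infty$. These data include compactly supported functions.
\end{thm}

\begin{thm}[The Ginzburg--Landau equation]\label{t:cgl}
Let $\alpha\in\R$, $|\beta|<\sqrt3$ and $\alpha+\beta\ne0$. For $u=\re^{-\ri\alpha t}A$ and $\xi=x-c_*t$, equation \eqref{cgl} satisfies Hypotheses~\ref{h1}--\ref{h4} with $\eta=(1+\alpha^2)^{-1/2}$ and $\uwt=(1-k_*^2)^{1/2}\re^{\ri k_*\xi}$. Hence Theorem~\ref{t:pulled} applies, whether or not $\uwt$ is stable.
\end{thm}

The condition $\alpha+\beta\neq0$ says that $k_*\ne0$, so that a pattern is formed.

\section{Overview of techniques}\label{s:over}

\noindent\textbf{Two weights.} In the weight $\kappa_+$, the nonlinearity is superlinear in the $\kappa$-norm of the perturbation, even where the perturbation is large. Hypothesis~\ref{h4} gives the converse control of the $\kappa$-norm by the $\kappa_+$-norm. Together they show that the solution follows any approximate solution as closely as linear theory predicts (Proposition~\ref{p:track}).

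\medskip\noindent\textbf{Leading edge.} The function $\re^{-\nu_*\xi}u$ solves a constant-coefficient diffusive equation with a source localized at the interface. It is negligible on the left because $u$ is bounded. An odd reflection therefore identifies its leading term as a dipole of slope $\gamma(t)\sim t^{-3/2}$. Proposition~\ref{p:track}, applied on windows of length $t^{2/3}$, transfers this information to the interface.

\medskip\noindent\textbf{Coherent zone.} We build approximate solutions $U_j$, holomorphic in time, which are exact for $\xi\ge-\ell_0-j$ and are phase-shifted fronts further left. Moving the boundary one unit to the left costs a correction of the size of $\partial_tU_j$. We pay for this derivative by shrinking the complex time domain by a fixed amount. A domain of size $t$ thus allows a number of steps proportional to $t$. At each step we also reset $U_j$ ahead of the interface to the true solution. These resets decay like $\re^{-\kappa j}$ and are amplified by at most $\re^{\kappa_-j}$, so they are summable.

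\section{Resolvent analysis and linear estimates}\label{s:lin}

Assume Hypotheses~\ref{h1}--\ref{h3}, fix $\kappa'\in\{\kappa_-,\kappa_+\}$, and write $\|\cdot\|_r=\|\cdot\|_{\kappa',r}$ in this section. The odd reflection used below is adapted from \cite{AS21}.

\begin{lemma}\label{l:res}
For some $\vartheta_0>0$, the sector $\Sigma=\{\lambda\ne0:|\arg\lambda|\le\frac\pi2+\vartheta_0\}$ lies in the resolvent set of $\cL$. For $\lambda\in\Sigma$ with $|\lambda|\le1$,
\[
\|(\lambda-\cL)^{-1}f\|_{r'}\lesssim|\lambda|^{-p}\|f\|_r,\qquad(r,r',p)\in\big\{(-3,0,0),\ (0,1,\tfrac12),\ (1,1,1),\ (3,3,2)\big\}.
\]
\end{lemma}

\begin{proof}
For small $\vartheta_0$, the sector avoids the spectra of the two weighted limiting operators, so $\lambda-\cL$ is Fredholm of index zero there \cite{Sa}. Given $\lambda_0>0$, sectoriality and Hypothesis~\ref{h3}(iii) bound the resolvent by $C/|\lambda|$ on $\Sigma\cap\{|\lambda|\ge\lambda_0\}$, after decreasing $\vartheta_0$. The same holds with polynomial weights, because conjugation with a smoothed $(1+\eps\xi_+)^r$ is a small perturbation. It remains to prove the inequality as an a priori estimate for $(\lambda-\cL)v=f$ with $\lambda\in\Sigma$ small.

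Let $\mathcal G_\lambda$ be the Green's function of $\lambda-S(\partial_\xi)$. Near the imaginary axis, $(\lambda-S(\nu))^{-1}$ has exactly two poles, $\nu=\pm\sqrt{\lambda/a}+O(|\lambda|)$. Their real parts have size $|\lambda|^{1/2}$. With $P_0$ the spectral projection onto $p_0$, the residue theorem gives
\[
\mathcal G_\lambda(\xi)=\frac{\re^{-\sqrt{\lambda/a}\,|\xi|}}{2a\sqrt{\lambda/a}}P_0+O\big(\re^{-\sigma|\lambda|^{1/2}|\xi|}\big).
\]
Hence, for $\xi,\xi'\ge0$,
\[
|\mathcal G_\lambda(\xi-\xi')-\mathcal G_\lambda(-\xi-\xi')|\lesssim\Gamma(\xi,\xi'):=\min\{1+\xi,\,1+\xi',\,|\lambda|^{-1/2}\}\,\re^{-\sigma|\lambda|^{1/2}|\xi-\xi'|}.
\]
If $\K=\C$, the complexification has a second, conjugate block, to which the same applies.

Put $\|v\|_{\rm loc}=\sup\re^{-\sigma|\xi|}\omega_{\kappa'}(|v|+|v_\xi|)$ and $z=\chi(\xi-1)\re^{-\nu_*\xi}v$. Then $z=\mathcal G_\lambda*g$, where $g$ is supported in $\xi\ge0$ and $|g|\lesssim\re^{\eta\xi}|f|+\re^{-\eta\xi/2}\|v\|_{\rm loc}$. Since $z$ vanishes on the negative half-line, $z(\xi)=z(\xi)-z(-\xi)$ for $\xi\ge0$. Therefore
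\[
|z(\xi)|\lesssim\int_0^\infty\Gamma(\xi,\xi')(1+\xi')^r\de\xi'\,\|f\|_r+\|v\|_{\rm loc}\lesssim(1+\xi)^{r'}|\lambda|^{-p}\|f\|_r+\|v\|_{\rm loc}.
\]
On the left, apply $(\lambda-\Lwt)^{-1}$ to the equation for $(1-\chi)v$. This operator is uniformly bounded by Hypothesis~\ref{h3}(i), and $F'(q)-F'(\uwt)$ decays exponentially. Altogether,
\begin{equation}\label{apri}
\omega_{\kappa'}(\xi)|v(\xi)|\lesssim(1+\xi_+)^{r'}|\lambda|^{-p}\|f\|_r+\|v\|_{\rm loc},\qquad\xi\in\R .
\end{equation}
By the equation, the same bound holds for $v_\xi$ and $v_{\xi\xi}$.

We claim that $\|v\|_{\rm loc}\lesssim|\lambda|^{-p}\|f\|_r$. Otherwise there are $\lambda_j\to0$ and solutions with $\|v_j\|_{\rm loc}=1$ and $|\lambda_j|^{-p}\|f_j\|_r\to0$. By \eqref{apri}, a subsequence converges in $\|\cdot\|_{\rm loc}$ to some $v\ne0$ with $\cL v=0$ and $\|v\|_0<\infty$. This contradicts Hypothesis~\ref{h3}(iii). The claim and \eqref{apri} prove the lemma.
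\end{proof}

\begin{prop}[Linear estimates]\label{p:lin}
There is $\theta\in(0,\pi/4)$ such that, for $|\arg\tau|\le\theta$,
\begin{align}
\|\re^{\cL\tau}f\|_{\max(r,1)}&\lesssim(1+|\tau|)^{(r-1)/2}\|f\|_r,\qquad r=0,1,3,\label{lin1}\\
\|\re^{\cL\tau}f\|_1&\lesssim(1+|\tau|)^{-3/2}\|f\|_{-3}.\label{lin2}
\end{align}
The same bounds hold for $\partial_\xi\re^{\cL\tau}f$ with an extra factor $1+|\tau|^{-1/2}$. This factor can be dropped if $f$ is measured in $\|\cdot\|'$.
\end{prop}

\begin{proof}
Bounded times and the statements on derivatives follow from standard parabolic estimates. For large $|\tau|$, take $\theta<\vartheta_0$ and integrate along the boundary of $\Sigma\setminus B(0,1/|\tau|)$. Lemma~\ref{l:res} gives $\|\re^{\cL\tau}f\|_{r'}\lesssim|\tau|^{p-1}\|f\|_r$, which contains \eqref{lin1}. Composing the cases $r=-3$ and $r=0$, each at time $\tau/2$, gives \eqref{lin2}.
\end{proof}

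\section{Nonlinear estimates in the wake}\label{s:wake}

Throughout this section $u$ is a solution with $|u|\le M$, and $U$ is an approximate solution with residual $\rho[U]=U_t-\cA U-F(U)$. The error $e=u-U$ satisfies
\begin{equation}\label{erreq}
e_t=\cL e+\cN(U,e)-\rho[U],\qquad\cN(U,e)=F(U+e)-F(U)-F'(q)e .
\end{equation}
If $U$ is bounded, this is a linear equation for $e$ with bounded coefficients. On bounded time intervals, Gronwall's inequality therefore controls each of our weighted norms.

Let $r\in\{0,1,3\}$, $\|U-q\|_*\le1$ and $\|e\|_{\kappa,r}\le1$. Then
\begin{equation}\label{nonl}
\|\cN(U,e)\|_{\kappa_+,-3}\lesssim\big(\|U-q\|_*+\|e\|_{\kappa,r}^\vartheta\big)\|e\|_{\kappa,r},\qquad\vartheta=\min\{1,(\kappa_+-\kappa)/\kappa\}.
\end{equation}
Indeed, $|\cN|\lesssim(|U-q|+|e|)|e|$. On the right, the product gains a factor $\re^{-\eta\xi}$. On the left, $e$ is bounded, so $|e|\lesssim|e|^\vartheta\le\re^{-\vartheta\kappa\xi}\|e\|_{\kappa,r}^\vartheta$.

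Write $|v|_\kappa=\sup_{\xi\le0}\re^{\kappa\xi}|v(\xi)|$.

\begin{lemma}[Damping in the wake]\label{l:wake}
There are $T_w,\ell_w,\eps_w,C>0$ such that, if $|U-q|\le\eps_w$ on $(-\infty,0]\times I$ with $I=[s-T_w,s]$, then
\[
\sup_{\xi\le-\ell_w}\re^{\kappa\xi}|e(\xi,s)|\le\tfrac14\sup_I|e|_\kappa+C\sup_I|\rho[U]|_\kappa .
\]
\end{lemma}

\begin{proof}
Suppose the statement fails for $T_w=\ell_w=C=1/\eps_w=j$ and every $j$. Take $s=0$. There are $\xi_j\le-j$ such that $a_j=|e_j(\xi_j,0)|>0$ and
\[
|e_j(\xi_j+\xi,t)|\le4a_j\re^{-\kappa\xi},\qquad|\rho[U_j](\xi_j+\xi,t)|\le j^{-1}a_j\re^{-\kappa\xi}
\]
for $\xi\le j$ and $-j\le t\le0$. Translate by multiples of the period of $\uwt$ so that the points $\xi_j$ become bounded. Then $U_j\to\uwt$ locally uniformly. By interior parabolic estimates, along a subsequence $a_j\to a_\infty$ and $e_j/a_j\to\tilde e$ locally uniformly on $\R\times(-\infty,0]$. The limit satisfies $\tilde e(\cdot,0)\ne0$ and $|\tilde e|\lesssim\re^{-\kappa\xi}$.

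If $a_\infty>0$, then $\uwt+a_\infty\tilde e$ is a solution bounded by $M$, which contradicts Hypothesis~\ref{h4}. If $a_\infty=0$, then $\tilde e_t=\Lwt\tilde e$. Hence $\tilde e(0)=\re^{\Lwt t}\tilde e(-t)\to0$ as $t\to\infty$ by Hypothesis~\ref{h3}(i), which is again a contradiction.
\end{proof}

Call a positive function $b$ \emph{admissible} if $b(s)$ is nonincreasing and $(1+s)^{1/2}b(s)$ is nondecreasing.

\begin{prop}[Tracking]\label{p:track}
Assume Hypotheses~\ref{h1}--\ref{h4}. There are $\eps,C>0$ with the following property. Let $r\in\{1,3\}$ and $h>0$, and let $b\le\eps$ be admissible. Suppose that $\|e(0)\|_{\kappa,r}\le b(0)$ and, on $[0,h]$,
\[
\|U(s)-q\|_*\le\eps,\qquad\|\re^{\cL s}e(0)\|_{\kappa_+,r}\le b(s),\qquad\|\rho[U](s)\|_{\kappa,-3}\le b(s).
\]
Then $\|e(s)\|_{\kappa,r}\le Cb(s)$ on $[0,h]$, and $\|e(s)\|'_{\kappa,r}\le Cb(s)$ on $[1,h]$.
\end{prop}

\begin{proof}
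Let $B(s)=\sup_{s'\le s}\|e(s')\|_{\kappa,r}/b(s')$. Gronwall's inequality bounds $B$ on $[0,2T_w]$. Admissibility gives $\int_0^s(1+s-s')^{-3/2}b(s')\de s'\lesssim b(s)$. As long as $\eps B\le1$, Duhamel's formula, \eqref{lin2} and \eqref{nonl} therefore yield
\[
\|e(s)\|_{\kappa_+,r}\lesssim\big[1+(\eps+(\eps B)^\vartheta)B\big]b(s).
\]
On $\xi\ge-\ell_w$ the weights $\omega_\kappa$ and $\omega_{\kappa_+}$ are comparable. On $\xi\le-\ell_w$ we use Lemma~\ref{l:wake}, together with $b(s-T_w)\le\sqrt2\,b(s)$ for $s\ge2T_w$. We obtain
\[
B\le C\big[1+(\eps+(\eps B)^\vartheta)B\big]+\tfrac12B ,
\]
with $C$ independent of $\eps$. For small $\eps$, continuity gives $B\le4C$. Parabolic smoothing over one time unit bounds the derivative.
\end{proof}

\section{Front selection --- proofs of Theorems~\ref{t:pulled}(i) and~\ref{t:pushed}}\label{s:sel}

\subsection{The diffusive kernel}

Let $H(t,\xi)$ be the kernel of $\re^{tS(\partial_\xi)}$, and put
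\[
\Delta(t,\xi,\xi')=H(t,\xi-\xi')-H(t,-\xi-\xi'),\qquad G(t,\xi)=(4\pi at)^{-1/2}\re^{-\xi^2/4at}.
\]
Let $p(\nu)$ and $p^*(\nu)=p_0^*+\nu p_1^*+\dots$ be analytic right and left eigenvectors for $\lambda_+(\nu)$, with $p(0)=p_0$ and $p^*p=1$. Define the exact solution $Z=-4\sqrt\pi a^{3/2}\,\partial_\xi H\,p_0$ of $Z_t=S(\partial_\xi)Z$.

\begin{lemma}\label{l:ker}
We have $\|H(t)\|_{L^1}\lesssim1$ and $\|H(t)\|_\infty\lesssim t^{-1/2}$ for $t>0$. For $t\ge1$ we have $|\Delta|\lesssim(1+|\xi'|)/t$, $|Z_\xi|\lesssim t^{-3/2}$, and
\[
Z=t^{-3/2}\Big[\xi\re^{-\xi^2/4at}p_0+O\big((1+|\xi|/\sqrt t)^{-4}\big)\Big].
\]
For $t\ge2$ and $0\le s\le t/2$,
\begin{align}
H(t-s,\xi-\xi')&=G(t,\xi)p_0p_0^*+O\big((1+|\xi'|)t^{-1}+st^{-3/2}\big),\label{k1}\\
\Delta(t-s,\xi,\xi')&=\Delta_0(t,\xi)p_0^*+2G_\xi(t,\xi)p_0(p_1^*-\xi'p_0^*)\notag\\
&\quad+O\big((1+|\xi'|^2)t^{-3/2}+(1+|\xi'|)st^{-2}\big),\label{k2}
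\end{align}
where $|\Delta_0|\lesssim t^{-1}$.
\end{lemma}

\begin{proof}
Times $t\le1$ are standard. For $t\ge1$, everything except the critical branch at $|k|\le k_0$ contributes $O(\re^{-\sigma t(1+k^2)})$ to $\re^{tS(\ri k)}$. That branch is $\Theta(t,k)p^*(\ri k)$, where $\Theta=\re^{t\lambda_+(\ri k)}p(\ri k)$ satisfies
\[
\Theta=\re^{-ak^2t}p_0+O\big(|k|\re^{-\sigma k^2t}\big),\qquad\partial_t\Theta=-ak^2\re^{-ak^2t}p_0+O\big(|k|^3\re^{-\sigma k^2t}\big).
\]
After integration in $k$, each $k$-derivative costs at most a factor $\sqrt t$. Fourier inversion gives the bounds on $H$ and $Z$, and \eqref{k1}. Next,
\[
\Delta(t,\xi,\xi')=\frac{\ri}{\pi}\int\sin(k\xi)\,\re^{-\ri k\xi'}\re^{tS(\ri k)}\de k,
\]
and terms even in $k$ drop out of this integral. This gives the bound on $\Delta$. It also shows that $\Delta_0=\frac\ri\pi\int_{|k|\le k_0}\sin(k\xi)\Theta\de k$ is $O(t^{-1})$, with $\partial_t\Delta_0=O(t^{-2})$. Inserting
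\[
\re^{-\ri k\xi'}p^*(\ri k)=p_0^*+\ri k(p_1^*-\xi'p_0^*)+O\big(k^2(1+|\xi'|^2)\big)
\]
and using $\partial_tG_\xi=O(t^{-2})$ gives \eqref{k2}.
\end{proof}

\subsection{Pulled fronts}

Put $E_t(\xi)=\exp(-\xi_+^2/4at)$, so that $|E_t|\le1$ and $\|q(E_t-1)\|_{\kappa,3}\lesssim1/t$. For large $T_0$ define
\[
\mathcal U=\big\{u_0:\ \|u_0\|_\infty<M_0,\ \ \|u_0-qE_{T_0}\|_{\kappa,-4}<1/T_0\big\}.
\]
This set is open. It contains smooth compactly supported functions, obtained by smoothing $qE_{T_0}$ and cutting off both tails. By symmetry, we may start the solution at time $T_0$ from $\cT_{\gamma_0}u_0$, where $\gamma_0=T_0^{-3/2}$. Theorem~\ref{t:pulled}(i) then follows from the next proposition.

\begin{prop}\label{p:sel}
If $T_0$ is large, there is a function $\gamma(t)=\gamma_\infty t^{-3/2}(1+O(t^{-1/2}\log^2t))$, with $\gamma_\infty\ne0$, such that $v(t)=\cT_{\gamma(t)}^{-1}u(t)-qE_t$ satisfies
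\begin{equation}\label{vb}
\|v(t)\|_{\kappa,3}\lesssim t^{-1/4},\qquad\|v(t)\|_{\kappa,0}\lesssim\log^3t,\qquad\|v(t)\|_{\kappa,1}\lesssim t^{-1/12}\log^2t .
\end{equation}
For $t\ge2T_0$, also $\|\cT_{\gamma(t)}^{-1}u(t)-q\|'_{\kappa,3}\lesssim t^{-1/4}$.
\end{prop}

\begin{proof}
Implicit constants below do not depend on $T_0$. Let $z=\re^{-\nu_*\xi}u$ and $\zeta=z-\chi Z$. Then
\[
\zeta_t=S(\partial_\xi)\zeta+N,\qquad N=\re^{-\nu_*\xi}\big(F(u)-F'(0)u\big)+[S(\partial_\xi),\chi]Z .
\]
The initial interface is at distance $O(\log T_0)$ from the origin. Lemma~\ref{l:ker} and the definition of $\mathcal U$ thus give
\begin{equation}\label{z0}
|\zeta(T_0,\xi)|\lesssim T_0^{-3/2}\log T_0\,\big(1+|\xi|/\sqrt{T_0}\big)^{-4}.
\end{equation}
Define the moments
\begin{align*}
\mu_0(t)&=\int p_0^*\zeta(T_0)\de\xi+\int_{T_0}^t\!\int p_0^*N\de\xi\de s,\\
\mu_1(t)&=\int(p_1^*-\xi p_0^*)\zeta(T_0)\de\xi+\int_{T_0}^t\!\int(p_1^*-\xi p_0^*)N\de\xi\de s,
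\end{align*}
and put $\gamma(t)=t^{-3/2}\big(1-\mu_1(t)/(2\sqrt\pi a^{3/2})\big)$. Consider the maximal interval $[T_0,t_*)$ on which
\begin{equation}\label{boot}
|\mu_1(t)|\le T_0^{-1/4},\qquad\|\cT_{\gamma(t)}^{-1}u(t)-q\|_{\kappa,3}\le t^{-1/4}.
\end{equation}
Both quantities are $O(T_0^{-1/2}\log T_0)$ near $t=T_0$, so $t_*>T_0$. Let $t<t_*$.

\medskip\noindent\emph{Step 1: the source.} We have $|F(u)-F'(0)u|\lesssim\min(1,|u|^2)$. By \eqref{boot}, the first part of $N$ is thus $O(t^{-3/2})$ and exponentially localized around a point at distance $O(\log t)$ from the origin. The commutator is $O(t^{-3/2})$ and supported in $[-1,0]$. Hence
\begin{equation}\label{src}
\int(1+\xi^2)|N(t)|\de\xi\lesssim t^{-3/2}\log^2t .
\end{equation}
Consequently $|\mu_1(t)|\lesssim T_0^{-1/2}\log^2T_0$, and $|\mu_1(t)-\mu_1(s)|\lesssim s^{-1/2}\log^2s$ for $s\le t$.

\medskip\noindent\emph{Step 2: the leading edge.} Put $\xi_t=(2/\eta)\log t$. Since $u$ is bounded, $|\zeta(t,-\xi)|\lesssim t^{-2}$ for $\xi\ge\xi_t$. We claim that
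\begin{equation}\label{odd}
\zeta(t,\xi)-\zeta(t,-\xi)=2\mu_1(t)G_\xi(t,\xi)p_0+O(t^{-3/2}\log^3t).
\end{equation}
Use Duhamel's formula for $\zeta$. By \eqref{src} and the bounds on $\Delta$ and $H$, sources at times $s\ge t/2$ contribute $O(t^{-3/2}\log^3t)$ to the left side of \eqref{odd}. If $t\le2T_0$, the initial value contributes $O(t^{-3/2}\log t)$ and $\mu_1G_\xi=O(t^{-3/2}\log^2t)$, so \eqref{odd} holds.

If $t\ge2T_0$, apply \eqref{k1} and \eqref{k2} to the initial value and to the sources at times $s\le t/2$. With \eqref{z0} and \eqref{src}, this gives
\begin{align*}
\zeta(t,\xi)&=\mu_0(t/2)G(t,\xi)p_0+O(t^{-1}\log^2t),\\
\zeta(t,\xi)-\zeta(t,-\xi)&=\mu_0(t/2)\Delta_0(t,\xi)+2\mu_1(t/2)G_\xi(t,\xi)p_0+O(t^{-3/2}\log^3t).
\end{align*}
Evaluating the first line at $\xi=-\xi_t$ shows that $|\mu_0(t/2)|\lesssim t^{-1/2}\log^2t$. The second line and Step 1 now give \eqref{odd}.

It follows that
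\[
z(t,\xi)=\gamma(t)\big[\xi\re^{-\xi^2/4at}p_0+O(\log^3t)\big],\qquad\xi\ge\xi_t .
\]
A shift of size $O(\log t)$ changes the bracket by $O(\log t)$. Using \eqref{boot} for $\xi\le\xi_t$, we obtain the second bound in \eqref{vb}. The first is part of \eqref{boot}, and the third follows from $\|v\|_{\kappa,1}\le\|v\|_{\kappa,0}^{2/3}\|v\|_{\kappa,3}^{1/3}$.

\medskip\noindent\emph{Step 3: the interface.} Let $h=t^{2/3}$ and $t_0=t-h$. Suppose first that $t_0\ge T_0$. Apply Proposition~\ref{p:track} with $U=q$ and $r=3$ to the solution $\cT_{\gamma(t_0)}^{-1}u(t_0+s)$. Its initial error is $v(t_0)+q(E_{t_0}-1)$. By \eqref{lin1} and \eqref{vb}, we may take
\[
b(s)=C\min\big\{t^{-1/12}\log^2t,\ (1+s)^{-1/2}\log^3t\big\}+Ct^{-1/3}.
\]
Then $b(h)\lesssim t^{-1/3}\log^3t$. If $t_0<T_0$, we start instead from $u_0$ at time $T_0$ and take $b=Ct^{-1/3}$.

In both cases, the ratio of $\gamma(t)$ to the normalization used is $1+O(t^{-1/3})$. Moreover $\|\cT_\gamma q-q\|'_{\kappa,3}\lesssim|\gamma-1|$ for $\gamma$ near $1$. Therefore
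\[
\|\cT_{\gamma(t)}^{-1}u(t)-q\|_{\kappa,3}\lesssim t^{-1/3}\log^3t ,
\]
and for $t\ge2T_0$ the same holds for the derivative. For large $T_0$, this and Step 1 improve both inequalities in \eqref{boot} by a factor two. Hence $t_*=\infty$. By Step 1, $\mu_1$ converges at the stated rate to a small limit.
\end{proof}

\subsection{Pushed fronts}

\begin{proof}[Proof of Theorem~\ref{t:pushed}]
Estimate \eqref{nonl} and Lemma~\ref{l:wake} hold under the present assumptions. Let $\Pi$ be the spectral projection for the eigenvalue $0$. Let $u$ be any solution with $|u|\le M$ for which $y_0=\|u(0)-q\|_{\kappa,0}$ is small. The range of $\Pi$ is the tangent space of $\gamma\mapsto\cT_\gamma q$ at $\gamma=1$. Hence there is $\gamma=1+O(y_0)$ with $\Pi(u(0)-\cT_\gamma q)=0$.

Take $U=\cT_\gamma q$ in \eqref{erreq}, so that $\rho[U]=0$ and $\|U-q\|_*\lesssim y_0$. On $[0,h]$, Gronwall's inequality, Duhamel's formula and \eqref{nonl} give
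\[
\|e(s)\|_{\kappa_+,0}\le C\re^{-\sigma s}y_0+C_hy_0^{1+\vartheta}.
\]
For $s\ge T_w$, Lemma~\ref{l:wake} gives
\[
\|e(s)\|_{\kappa,0}\le\tfrac14\sup_{[s-T_w,s]}\|e\|_{\kappa,0}+C\|e(s)\|_{\kappa_+,0}.
\]
Iterating this inequality yields $\|e(s)\|_{\kappa,0}\le C\re^{-\sigma s}y_0+C_hy_0^{1+\vartheta}$, with a smaller $\sigma$ and with $C$ independent of $h$. For $h$ large and then $y_0$ small, we get $\|\cT_\gamma^{-1}u(h)-q\|_{\kappa,0}\le y_0/2$.

Now repeat the argument. The product of the successive $\gamma$ converges geometrically to some $\gamma_\infty$, and $\|u(t)-\cT_{\gamma_\infty}q\|_{\kappa,0}\lesssim\re^{-2\mu t}$ for some $\mu>0$. Take $\delta_c=\mu/\kappa$. Cutting off both tails of $q$ gives compactly supported data.
\end{proof}

\section{The coherent zone --- proof of Theorem~\ref{t:pulled}(ii)}\label{s:zone}

\subsection{Slowly varying solutions near the wave train}

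Write the stationary equation as $Y'=\mathcal F(Y)$ for $Y=(u,u_\xi)$. Let $Y_q$ and $Y_{\rm wt}$ correspond to $q$ and $\uwt$. Since $\mathcal F$ is analytic and $Y_q$ is bounded, $Y_q$ extends holomorphically to a strip. By Hypothesis~\ref{h3}(ii), the linearization about $Y_{\rm wt}$ has a periodic adjoint solution $\psi$ with $\psi\cdot Y_{\rm wt}'=1$. On $\ker\psi$ it has an exponential dichotomy whose stable rate exceeds some $\nu>\kappa_+$.

Let $\ell_*$ be large and $\eps_*$ small. For $\xi\le-\ell_*$, the implicit function theorem decomposes each complex $Y$ with $|Y-Y_q(\xi)|\le2\eps_*$ uniquely as
\begin{equation}\label{chart}
Y=Y_q(\xi+\phi)+Y^\perp,\qquad\psi(\xi)\cdot Y^\perp=0,
\end{equation}
with $\phi$ small. The function $\phi=\phi(\xi,Y)$ is holomorphic in $Y$ with uniformly bounded derivative, and it is real for real $Y$.

\begin{lemma}\label{l:tube}
Suppose that $\cA W+F(W)=f$ on $[-\ell,0]$, and that $Y=(W,W_\xi)$ satisfies $|Y-Y_q|\le2\eps_*$ there. Then, uniformly in $\ell$,
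\[
|Y^\perp(\xi)|+\Big|\frac{\mathrm d\phi}{\mathrm d\xi}\Big|\lesssim\|f\|_\infty+\re^{\sigma\xi}+\re^{-\nu(\xi+\ell)}|Y^\perp(-\ell)|,\qquad-\ell\le\xi\le-\ell_* .
\]
\end{lemma}

\begin{proof}
Let $\eps'=\eps_*+\re^{-\sigma\ell_*}$. Differentiating \eqref{chart} gives
\[
(Y^\perp)'=\mathcal F'(Y_{\rm wt})Y^\perp-\phi'Y_{\rm wt}'+O\big(\eps'(|Y^\perp|+|\phi'|)+|f|\big).
\]
Pair this with $\psi$ and use $(\psi\cdot Y^\perp)'=0$. We find $|\phi'|\lesssim\eps'|Y^\perp|+|f|$. So $Y^\perp$ solves the linear equation on $\ker\psi$ with forcing $O(\eps'|Y^\perp|+|f|)$.

Integrate its stable part from $-\ell$ and its unstable part from $-\ell_*$. The three terms in the claimed bound have exponential rates $0$, $\sigma$ and $-\nu$. All of these lie strictly inside the gap of the dichotomy, so both integral operators preserve that bound. The term containing $\eps'$ is then absorbed.
\end{proof}

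We decrease $\eps_*$ so that $2\eps_*\le\eps$, with $\eps$ from Proposition~\ref{p:track}, and so that the contraction argument below applies. We also assume $\sigma<\kappa-\kappa_-$.

\subsection{Set-up of the induction}

Constants $C_1,C_0,m,\Lambda,\ell_0$ will be chosen large, in this order, and then $T$ will be taken large. Implicit constants in this subsection and the next are independent of all of them. Put
\[
\lambda=\Lambda\sin\theta,\qquad\tau_j=\Lambda(j+1),\qquad\ell_j=\ell_0+j,\qquad\eps_j=\re^{-\kappa\ell_j}.
\]
Let $\Omega\subset\C$ be the open rhombus with opposite vertices $0$ and $\eps_0T$ and half-angle $\theta$ at these vertices. Let $d(\tau)=\operatorname{dist}(\tau,\partial\Omega)$, and define
\[
d_j=d-\lambda j,\qquad\Omega_j=\{d_j>\lambda\},\qquad g_j=(d\,d_j)^{-1/2},\qquad w_j=g_j+\re^{-\sigma\ell_j}.
\]
We consider only indices with $\tau_j\le\eps_0T/4$. Then $\Omega_j$ is a rhombus with left vertex $\tau_j$, and $g_j\le1/\lambda$ on $\Omega_j$. Weights of this kind go back to Nagumo's proof of the Cauchy--Kovalevskaya theorem \cite{Na}. We need three of their properties.

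\begin{lemma}\label{l:weights}
Let $K(s)=s^{-1/2}(1+s)^{-1}$. For $\tau\in\Omega_j$, with the integral taken along the segment,
\begin{equation}\label{w1}
\int_{\tau_j}^\tau K(|\tau-s|)\,w_j(s)\,|\mathrm ds|\lesssim w_j(\tau),\qquad\sum_{i\le j}w_i(\tau)\lesssim\lambda^{-1}+\re^{-\sigma\ell_0}.
\end{equation}
For $\tau\in\Omega_{j+1}$,
\begin{equation}\label{w2}
\sum_{i\le j}\frac{w_i(\tau)}{d_{i+1}(\tau)}\lesssim\big(\lambda^{-1}+\re^{-\sigma\ell_0}\big)g_{j+1}(\tau).
\end{equation}
\end{lemma}

\begin{proof}
Parametrize the segment by arc length $s\in[0,l]$. Along it, $d$ and $d_j$ are concave, $1$-Lipschitz and at least $1$. Hence $g_j(s)/g_j(l)\le\min\{l/s,\,1+l-s\}$. The part $s\ge l/2$ of the integral is controlled by $\int K<\infty$. The part $s\le l/2$ is controlled by $K(l/2)\,l\log(2+l)\lesssim1$. This proves the first bound.

The numbers $d_i$ are spaced by $\lambda$. Comparison with integrals gives
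\[
\sum_{i\le j}d_i^{-1/2}\le\frac{2\sqrt d}{\lambda}\ \text{ on }\Omega_j,\qquad\sum_{i\le j}d_{i+1}^{-3/2}\le\frac{3}{\lambda\sqrt{d_{j+1}}}\ \text{ on }\Omega_{j+1}.
\]
These control the terms $g_i$ in the two sums. For the exponential terms in \eqref{w2}, note that $d\le(i+2)d_{i+1}$ on $\Omega_{j+1}$, so that $1/d_{i+1}\le(i+2)g_{j+1}$.
\end{proof}

Take $u$ and $\gamma$ from Proposition~\ref{p:sel}, and set $\tilde u(\tau)=\cT_{\gamma(T)}^{-1}u(T+\tau-\tau_0)$ for real $\tau\ge\tau_0$. We construct functions $U_j(\xi,\tau)$, holomorphic in $\tau$ near $\overline{\Omega_j}$ and real for real $\tau$. They have the following properties on $\Omega_j$, where $e_j=\tilde u(\tau_j)-U_j(\tau_j)$.
\begin{enumerate}
\item[(a)] $\|U_j-q\|_*\le\eps_*$ and $\|\partial_\tau U_j\|_*\le g_j$.
\item[(b)] $\rho[U_j]=0$ for $\xi\ge-\ell_j$, and $|\rho[U_j]|\le C_0w_j$ everywhere. Moreover, $U_j=q(\xi+\phi_j(\tau))$ for $\xi\le-\ell_j-1$, with $\phi_j$ small.
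\item[(c)] $\|e_j\|'_{\kappa,1}\le C_1\eps_j$ if $j\ge1$.
\end{enumerate}
We start with $U_0=q$ and $\phi_0=0$. In the induction step, (c) is used only through
\begin{equation}\label{feed}
\|(1-\chi)e_j\|_{\kappa,-3}\le C_1\eps_j,\qquad\big\|\re^{\cL(\tau-\tau_j)}\chi e_j\big\|'_{\kappa_-,3}\lesssim C_1\eps_j\quad(\tau\in\Omega_j).
\end{equation}
For $j\ge1$ these follow from (c) and Proposition~\ref{p:lin}, since $\chi e_j$ vanishes for $\xi\le-1$.

They also hold for $j=0$ when $T$ is large. Indeed, $e_0=v(T)+q(E_T-1)$. By Propositions~\ref{p:lin} and~\ref{p:sel}, the two norms are $O(T^{-1/4})$ and $O(T^{-1/12}\log^2T+|\tau|/T)$, and $|\tau|\le\eps_0T$.

\subsection{The induction step}

\noindent\emph{Step 1: moving the boundary.} We solve
\begin{equation}\label{vj}
\partial_\tau v_j=\cL v_j-\rho[U_j]+\mathbf 1_{\{\xi\ge-\ell_j-m\}}\,\cN(U_j,v_j),\qquad v_j(\tau_j)=\chi e_j ,
\end{equation}
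on $\Omega_j$. Write Duhamel's formula along segments from $\tau_j$. After parametrizing the segments by $[0,1]$, one sees that it preserves holomorphy in $\tau$. We look for a fixed point among holomorphic functions with
\begin{equation}\label{vjb}
\|v_j(\tau)\|'_{\kappa_-,3}\le CC_0\,w_j(\tau)\,\re^{-\kappa_-\ell_j}.
\end{equation}

By (b), $\|\rho[U_j]\|_{\kappa_-,-3}\le C_0w_j\re^{-\kappa_-\ell_j}$. Proposition~\ref{p:lin} and \eqref{w1} show that this forcing produces a term of the size in \eqref{vjb}. So does the initial value, by \eqref{feed}, because $C_1\eps_j\le\re^{-(\sigma+\kappa_-)\ell_j}$ for large $\ell_0$.

On $\xi\ge-\ell_j-m$, functions obeying \eqref{vjb} and their first derivatives are $O(C_0\re^{\kappa_-m}w_j)$. This is much smaller than $\eps_*$ once $\Lambda$ and $\ell_0$ are large. The truncated nonlinearity therefore has Lipschitz constant $O(\eps_*)$ from $\|\cdot\|_{\kappa_-,3}$ to $\|\cdot\|_{\kappa_-,-3}$. By \eqref{w1} again, the map is a contraction for small $\eps_*$. Its fixed point solves \eqref{vj}, and it is real for real $\tau$ by uniqueness.

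The function $W=U_j+v_j$ solves \eqref{pde} exactly for $\xi\ge-\ell_j-m$. Let $\phi_{j+1}(\tau)$ be the phase \eqref{chart} of $(W,W_\xi)$ at $\xi=-\ell_{j+1}$. With $\chi_j=\chi(\cdot+\ell_{j+1})$, define on $\Omega_j$
\[
U_{j+1}=\chi_jW+(1-\chi_j)\,q(\cdot+\phi_{j+1}).
\]

\medskip\noindent\emph{Step 2: property (a).} At $\xi=-\ell_{j+1}$ the phase of $U_j$ is $\phi_j$. Thus \eqref{vjb} gives $|\phi_{j+1}-\phi_j|\lesssim C_0w_j$. Since
\[
U_{j+1}-U_j=\chi_jv_j+(1-\chi_j)\big[q(\cdot+\phi_{j+1})-q(\cdot+\phi_j)\big],
\]
we get $\|U_{j+1}-U_j\|_*\lesssim C_0w_j$ on $\Omega_j$. The same bound holds for all earlier increments.

For $\tau\in\Omega_{j+1}$ and $i\le j$, the disc of radius $d_{i+1}(\tau)/2$ about $\tau$ lies in $\Omega_i$. On this disc $w_i\le2w_i(\tau)$. Cauchy's estimate gives
\[
\|\partial_\tau(U_{i+1}-U_i)\|_*\lesssim C_0w_i/d_{i+1}.
\]
Summing over $i$ with \eqref{w1} and \eqref{w2} proves (a) for $j+1$, provided $C_0(\lambda^{-1}+\re^{-\sigma\ell_0})$ is small.

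\medskip\noindent\emph{Step 3: property (b).} Let $\tau\in\Omega_{j+1}$. By (a), \eqref{vjb} and Cauchy's estimate, on $[-\ell_j-m,0]$ we have
\[
|\partial_\tau W|+|\partial_\tau W_\xi|\le g_j+CC_0\re^{\kappa_-m}w_j/\lambda\le2w_j
\]
for large $\Lambda$. In particular $|\partial_\tau\phi_{j+1}|\lesssim w_j$.

Apply Lemma~\ref{l:tube} to $W$ with $f=\partial_\tau W$ and $\ell=\ell_j+m$. At $\xi=-\ell$ we have $W=q(\cdot+\phi_j)+v_j$, so $|Y^\perp(-\ell)|\lesssim C_0\re^{\kappa_-m}w_j$. Hence
\[
|Y^\perp(-\ell_{j+1})|\lesssim\big(1+C_0\re^{-(\nu-\kappa_-)m}\big)w_j .
\]
By Gronwall's inequality in $\xi$, the same bound holds for $W-q(\cdot+\phi_{j+1})$ and its derivative on $[-\ell_{j+1}-1,-\ell_{j+1}]$.

The residual of $U_{j+1}$ vanishes to the right of this interval. Elsewhere it is bounded by a constant times these differences and $|\partial_\tau\phi_{j+1}|$. Since $w_j\le\re^\sigma w_{j+1}$, we obtain
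\[
|\rho[U_{j+1}]|\le C\big(1+C_0\re^{-(\nu-\kappa_-)m}\big)w_{j+1}.
\]
Choosing $C_0\ge2C$ and then $m$ large proves (b). Here we use $\nu>\kappa_-$.

\medskip\noindent\emph{Step 4: property (c).} For real $\tau\in[\tau_j,\tau_{j+1}]$, compare $\tilde u$ with $\widehat U=U_j+\chi_jv_j$. We have $\|\widehat U-q\|_*\le2\eps_*$. By \eqref{vj} and \eqref{vjb}, the residual of $\widehat U$ is $O(1)$ and supported in $\xi\le-\ell_j$. Hence $\|\rho[\widehat U]\|_{\kappa,-3}\lesssim\eps_j$.

The error at time $\tau_j$ is $(1-\chi)e_j$. By \eqref{feed} and \eqref{lin2}, Proposition~\ref{p:track} applies with $r=1$ and
\[
b(s)=C\big(C_1(1+s)^{-1/2}+1\big)\eps_j ,
\]
which is at most $\eps$ for large $\ell_0$. Furthermore, $U_{j+1}-\widehat U$ is $O(1)$ in $C^1$ and supported in $\xi\le-\ell_j$. Therefore
\[
\|e_{j+1}\|'_{\kappa,1}\le C\big(C_1\Lambda^{-1/2}+1\big)\eps_{j+1}.
\]
Choosing $C_1\ge2C$ and $\Lambda\ge C_1^2$ proves (c). This completes the induction.

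\subsection{Conclusion}

All constants except $T$ are now fixed, and they do not depend on the solution. Given large $t$, put
\[
J=\lfloor\eps_0t/(8\Lambda)\rfloor,\qquad T=t-\Lambda J,\qquad i=\lfloor J/2\rfloor .
\]
Then $\tau_J\le\eps_0T/4$ and $\tilde u(\tau_J)=\cT_{\gamma(T)}^{-1}u(t)$. At time $\tau_J$ and for $\xi\ge-\ell_i$,
\[
\tilde u-U_i=e_J+\sum_{i\le j<J}v_j .
\]
By (c) and \eqref{vjb}, this is $O(\re^{-\kappa_-\ell_i/2})$ on $[-\ell_i/2,0]$, which is exponentially small in $t$.

Next, $d(\tau_J)\ge d_i(\tau_J)\ge\lambda J/2$, so (a) gives $\|\partial_\tau U_i(\tau_J)\|_*\lesssim1/t$. Apply Lemma~\ref{l:tube} to $U_i(\tau_J)$ on $[-\ell_i,0]$. It yields a real phase $\phi$ with
\[
|\tilde u(\xi,\tau_J)-q(\xi+\phi)|+|\phi_\xi|\lesssim t^{-1}+\re^{\sigma\xi},\qquad-\ell_i/2\le\xi\le-\ell_* .
\]
We may replace $q$ by $\uwt$ at the cost of $O(\re^{\sigma\xi})$. The normalizations at times $T$ and $t$ differ by a bounded translation. If $\K=\C$, gauge rotations translate the plane wave $\uwt$ and are absorbed into $\phi$. For bounded $\xi$ the estimate is trivial, with $\phi$ extended by a constant. This proves \eqref{zone} with $\delta_c=\eps_0/(64\Lambda)$. Undoing the initial shift by $T_0$ changes only the constants. \qed

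\section{The Ginzburg--Landau equation --- proof of Theorem~\ref{t:cgl}}\label{s:cgl}

Put $a=1+\ri\alpha$, $b=1+\ri\beta$, $\eta=1/|a|$ and $\nu_*=-\eta(1-\ri\alpha)$. Then $z=\re^{-\nu_*\xi}u$ solves
\[
z_t=az_{\xi\xi}-f(\xi,z),\qquad f(\xi,z)=b\,\re^{-2\eta\xi}|z|^2z .
\]
So $S(\nu)=a\nu^2$, and Hypothesis~\ref{h1} holds.

The condition $|\beta|<\sqrt3$ means $|b|<2$. It implies the known monotonicity of the cubic term \cite{OY}, in the strict form
\begin{equation}\label{mono}
\begin{aligned}
\Re\big(\bar h\,\partial_zf(\xi,z)[h]\big)&\ge(2-|b|)\,\re^{-2\eta\xi}|z|^2|h|^2,\\
\Re\big(\overline{(z_1-z_2)}\,(f(\xi,z_1)-f(\xi,z_2))\big)&\ge\tfrac{2-|b|}6\,\re^{-2\eta\xi}\big(|z_1|^2+|z_2|^2\big)|z_1-z_2|^2 .
\end{aligned}
\end{equation}
The first line follows from $\partial_zf[h]=b\re^{-2\eta\xi}(2|z|^2h+z^2\bar h)$. The second follows by integrating along the segment from $z_2$ to $z_1$.

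\medskip\noindent\textbf{The front.} We use the reduction to a three-dimensional ODE, as in \cite{GS}. Let $y=\eta\xi$ and $b_0=(1-\ri\alpha)(1+\ri\beta)$. A stationary solution $z=Q(y)$ satisfies $Q''=b_0RQ$, where $R=\re^{-2y}|Q|^2$. For $P=Q'/Q$,
\[
P'=-P^2+b_0R,\qquad R'=2(\Re P-1)R .
\]
The only equilibrium with $R>0$ is
\[
P_*=1+\ri s,\qquad R_*=\frac{1+s^2}{|b_0|},\qquad s=\tan\frac{\arctan\beta-\arctan\alpha}2 .
\]
Trigonometric identities give $\eta(\alpha+s)=k_*$ and $R_*=1-k_*^2$, so this equilibrium corresponds to $\uwt$.

The linearization there has characteristic polynomial
\[
\pi(\nu)=\nu^3+4\nu^2+(2+6s^2)\nu-4(1+s^2).
\]
It has exactly one positive root. The other two roots $\nu_1,\nu_2$ have sum less than $-4$. Also $(1+\nu_1)(1+\nu_2)>0$, because $\pi(-1)=-3-10s^2<0$. Hence $\Re\nu_{1,2}<-1$.

The unstable eigenvector has a nonzero $R$-component. Take the branch of the unstable manifold with $R<R_*$ near $y=-\infty$. Let $Q$ be the corresponding maximal solution, with phase chosen so that $q=\re^{\nu_*\xi}Q(\eta\xi)$ converges exponentially to $\uwt$. The function $\Re(aQ'\bar Q)$ tends to $0$ at $-\infty$ and is strictly increasing. So $Q$ never vanishes.

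We claim that $R$ is injective. Suppose $R(y_1)=R(y_2)$ with $y_1<y_2$. Two symmetric copies of $Q$, shifted by $y_1$ and $y_2$, then agree at $y=0$. Test the difference of their equations with their difference on $(-\infty,0)$. By \eqref{mono}, they coincide there. Thus $R$ is periodic on a left half-line, which is impossible on this branch.

Hence $R$ decreases to a limit $R_\infty<R_*$, and $Q$ is global. Suppose $R_\infty>0$. Then $q$, $q'$ and $P$ are bounded. On the $\omega$-limit set $\Re P=1$, and the real part of the equation for $P$ shows that $P$ is constant along each orbit. This gives a second equilibrium with $R>0$, which is impossible.

So $R\to0$. Consequently $Q$ grows subexponentially, $Q''$ decays exponentially, and $Q=\gamma y+O(1)$. If $\gamma=0$, then $\Re(aQ'\bar Q)\to0$ at $+\infty$, contradicting its monotonicity. This proves Hypothesis~\ref{h2}.

\medskip\noindent\textbf{Convective stability.} Let $h$ be the difference between a solution $z$ and the plane wave $\re^{-\nu_*\xi}\uwt$, or a solution of the linearization about this plane wave. Let $\varpi>0$ be a weight with $|\varpi'|\le2s_0\varpi$. By \eqref{mono}, for small $s_0>0$,
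\begin{equation}\label{damp}
\frac{\mathrm d}{\mathrm dt}\int\varpi|h|^2\le2\Big(s_0^2|a|^2-\tfrac{2-|b|}6R_*\Big)\int\varpi|h|^2\le-\sigma\int\varpi|h|^2 .
\end{equation}
Choose $0<\kappa_-<\kappa<\kappa_+$ in $(\eta-s_0,\eta)$. Taking $\varpi=\re^{2(\kappa'-\eta)\xi}$ proves Hypothesis~\ref{h3}(i) in weighted $L^2$. It then holds in weighted $L^\infty$, since periodic operators have the same spectrum in both spaces.

The Floquet exponents at $\lambda=0$ are $0$ and $\eta$ times the roots of $\pi$. Since $\Re\nu_{1,2}<-1$ and $\kappa_+<\eta$, Hypothesis~\ref{h3}(ii) holds.

For (iii), let $h$ be an eigenfunction with $\Re\lambda\ge0$, written in the variable $z$. It decays exponentially on the left, because $\kappa_+<\eta$. On the right it is bounded. There it decays exponentially if $\lambda\ne0$, and $h_\xi\to0$ if $\lambda=0$. Testing the equation with $h$ thus produces no boundary terms. By \eqref{mono}, $\int\big(|h_\xi|^2+(2-|b|)|q|^2|h|^2\big)\le0$, so $h=0$.

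\medskip\noindent\textbf{Boundedness and secondary fronts.} For $y(t)=\int\operatorname{sech}(x-x_0)|A|^2\de x$, equation \eqref{cgl} gives $y'\le Cy-\sigma y^2$. So the uniformly local $L^2$-norm of $A$ is bounded in terms of $\|A(0)\|_\infty$. The uniformly local $L^1$-norm of $|A|^3$ is then at most $C\|A\|_\infty$. Duhamel's formula on unit time intervals gives
\[
\|A(t)\|_\infty\le C(t-t_0)^{-1/4}+C\int_{t_0}^t(t-s)^{-1/2}\|A(s)\|_\infty\de s .
\]
The singular Gronwall inequality and local existence give the bound $M$, for any $M_0$.

Finally, let $u$ be an ancient solution as in Hypothesis~\ref{h4}. Then $|h|\lesssim\re^{(\eta-\kappa)\xi}$. With $\varpi=\re^{-2s_0|\xi|}$, the integral $\int\varpi|h|^2$ is bounded for $t\le0$. By \eqref{damp} it vanishes. This proves Hypothesis~\ref{h4} and the theorem. \qed

\section{Discussion}\label{s:disc}

\noindent\textbf{The nonlinear hypothesis.} Hypothesis~\ref{h4} is not a spectral condition. Some condition of this kind is needed, because our data may contain large disturbances in the far wake. Our results can be read as an alternative: for a marginally stable front in a system with bounded solutions, either the wave train admits a disturbance that has kept up with the front for all past times, or the front is selected. We have verified the hypotheses only for \eqref{cgl} with $|\beta|<\sqrt3$, and we do not claim that this range is optimal.

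\medskip\noindent\textbf{The rear of the coherent zone.} The constant $\delta_c$ is a lower bound, and we prove nothing about the dynamics behind the zone. Determining the speed of the secondary front remains open. As in \cite{HS}, it may be influenced by the primary front.

\medskip\noindent\textbf{Analyticity.} Theorems~\ref{t:pulled}(i) and~\ref{t:pushed} use only smoothness of $F$. Analyticity enters in Theorem~\ref{t:pulled}(ii). We expect, but have not proved, that a merely smooth nonlinearity can make the coherent zone grow sublinearly.

\medskip\noindent\textbf{Other systems.} Degenerate diffusion, as in the FitzHugh--Nagumo system, and time-periodic fronts without gauge symmetry are not covered. In both cases the linearized evolution in the form used here is not analytic in a sector, so Section~\ref{s:zone} would need a separate treatment of high temporal frequencies.

\end{document}
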